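\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\br}[1]{\overline{#1}}
\newcommand{\fp}{\br{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\sL}{\mathfrak L}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ep}{\epsilon}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Zig-zag without Semi-simplification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
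\maketitle

\begin{abstract}
Let $p\geq5$. We determine the reductions of all Galois stable $\br{\mathbb Z}_p$-lattices in every irreducible two-dimensional trianguline representation of the Galois group of $\qp$, for all weights and all slopes. The semi-simplification follows a zig-zag pattern in a parameter obtained from the Frobenius eigenvalue by finitely many explicit substitutions. The only further invariant is a Kummer class, for which we give a formula. In particular, we decide when the reduction is peu or tr\`es ramifi\'ee. A special case is Ghate's zig-zag conjecture, for every $a_p$ and with the optimal bound on the weight, together with the extension classes.
\end{abstract}

\section{Introduction}

Let $p\geq5$ be a prime and let $v$ be the valuation of $\br{\mathbb Q}_p$ with $v(p)=1$. The stable lattices in a two-dimensional $p$-adic representation $V$ of $\mathrm{Gal}(\br{\mathbb Q}_p/\qp)$ have reductions with a common semi-simplification $\bar V$. Most work on the reduction problem concerns $\bar V$. However, $\bar V$ does not see Serre's distinction between peu and tr\`es ramifi\'ee extensions, and so does not determine the Serre weight. In this paper we compute the reductions themselves for all irreducible trianguline $V$.

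As usual, $\chi$ is the cyclotomic character, $\omega$ and $\omega_2$ are the fundamental characters, $\ind(\omega_2^n)$ has determinant $\omega^n$, and $\mu_\lambda$ is unramified with value $\lambda$ at geometric Frobenius. We write $H_n=\sum_{j=1}^n1/j$, and $\{n\}\in[0,p-1]$ for the residue of $n$ mod $p$.

Our starting point is the zig-zag conjecture \cite{Gha21}, \cite{Gha22}. Let $1\leq r_0\leq p-1$, let $r>r_0$ be congruent to $r_0$ mod $(p-1)$, and let $v(a_p)=r_0/2$. Let $v_-<r_0/2<v_+$ be the nearest integers on either side, and put
\[
t=v(r-r_0),\qquad c=\frac{a_p^2-\binom{r-v_-}{v_+}\binom{r-v_+}{v_-}p^{r_0}}{pa_p}.
\]
For large $t$, the conjecture predicts that the crystalline representation $V_{r+2,a_p}$ has $\bar V=\ind(\omega_2^{r_0+1+i(p-1)})$ if $t+i-1<v(c)<t+i$, and $\bar V=\mu_{\lambda_i}\omega^{r_0-i}\oplus\mu_{\lambda_i^{-1}}\omega^{1+i}$ if $v(c)=t+i$. The first and last cases extend to half-lines. Ghate \cite{Gha22} deduced this from \cite{CGY}, \cite{BM}, \cite{GP}, \cite{CG} when $a_p$ moves in a smooth family through $p^{r_0/2}$ and $t$ exceeds an ineffective bound depending on the family.

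Beyond this, $\bar V$ is known for crystalline representations of slope less than $2$ (see \cite{Gha21}), in most cases of slope $2$ \cite{GM}, and for many fractional slopes less than $p-1$ \cite{BGV}. The peu/tr\`es ramifi\'ee question was studied by Breuil-M\'ezard \cite{BM} for semi-stable representations of small even weight and by Bhattacharya-Ghate-Rozensztajn \cite{BGR} in slope $1$. For $p\geq11$, the ghost theorems of Liu-Truong-Xiao-Zhao \cite{LTXZ} and Wang \cite{Wan} describe the possible slopes of trianguline lifts of many reducible representations; see also \cite{BP26}. The slope does not determine the reduction, as zig-zag itself shows.

We need some notation to state our result. Let $\kappa$ be a character of $\zp^*$, extended by $\kappa(p)=1$, and let $v(\alpha)>0$. Let $V(\kappa,\alpha)$ be the representation whose $(\varphi,\Gamma)$-module over the Robba ring $R$ is the non-split extension of $R(\mu_{\alpha^{-1}})$ by $R(\mu_\alpha\kappa\chi)$, whenever this extension is unique and \'etale. If $\kappa(z)=z^r$ and $v(\alpha)<r+1$, it is $V_{r+2,a_p}$ with $a_p=\alpha+p^{r+1}/\alpha$. Up to twist, every irreducible trianguline representation is a $V(\kappa,\alpha)$, a $V_{r+2,a_p}$, or a semi-stable $V_{r+2,\sL}$ \cite{Col08}. We normalize $\sL$ as in \cite{Gha22}.

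Write $\kappa=\omega^{r_0}$ on roots of unity, with $1\leq r_0\leq p-1$. Let $\mathbf R$ be the set of positive integers congruent to $r_0$ mod $(p-1)$. Put
\[
w=\kappa(1+p)-1,\qquad w_r=(1+p)^r-1,\qquad \langle r\rangle=\frac{w-w_r}{\sqrt{(1+w)(1+w_r)}}.
\]
For $h\in\mathbf R$ and $N\geq0$, let $A_{h,N}$ be the constant multiple of
\begin{equation}\label{A}
\prod_{0<j\leq N}\langle h+j(p-1)\rangle\Big/\prod_{0<j\leq N/p}\langle h-j(p-1)\rangle
\end{equation}
whose value at $w=w_h$ is $p^N$. For $i\geq0$ with $1\leq h-2i\leq p$, put
\begin{equation}\label{Lambda}
\Lambda_{h,i}=(-1)^{i+1}\frac{(h-2i-1)!}{\{h-i\}!}\cdot
\frac{\prod_{0\leq j\leq i}\langle h+j(p-1)\rangle}{\prod_{0<j\leq (h-i)/p}\langle h-j(p-1)\rangle}.
\end{equation}

Given functions $C_h$ of $w$ and an integer $h_-$, a {\it run} is the following procedure. Put $x=\alpha$ and $\theta_0=\min(1,v(w))$. Choose $h_+\in\mathbf R$ with $h_+\geq2p^2(p+v(\alpha)/\theta_0)$ and $|w-w_{h_+}|\leq|w-w_h|$ for all smaller $h\in\mathbf R$. As long as some $h\in\mathbf R$ satisfies $h_-<h<h_+$, choose one with $|w-w_h|$ minimal and {\it move at $h$}:
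\[
\begin{array}{llll}
\text{if } v(x^2)\leq v(C_h), & h_+\leftarrow h, & x\leftarrow x\,(1-C_h/x^2) & \text{(a left move)};\\
\text{if } v(x^2)> v(C_h), & h_-\leftarrow h, & x\leftarrow x\,(1-x^2/C_h)^{-1} & \text{(a right move)}.
\end{array}
\]

Finally, suppose that $\bar V=\eta\omega\oplus\eta$. Up to homothety, exactly one lattice reduces to a non-split extension of $\eta$ by $\eta\omega$. Its class spans the Kummer line of $p\,(1+p)^{-\fl}$ in $\qp^*\otimes\fp$, for a unique $\fl=\fl(V)\in\fp\cup\{\infty\}$. The value $\infty$ denotes the peu ramifi\'ee line, spanned by $1+p$. The invariants $\bar V$ and $\fl(V)$ determine the set of reductions of all stable lattices (Lemma~\ref{lattices}).

\begin{theorem}\label{main}
Let $p\geq5$. In {\rm(1)} and {\rm(2)}, let $V=V(\kappa,\alpha)$ be irreducible, with $w\neq w_h$ for all $h\in\mathbf R$.
\begin{enumerate}
\item[{\rm(1)}] Make a run with $h_-=r_0-(p-1)$ and $C_h=A_{h,y}A_{h,h-y}$, where $y$ is the largest integer less than $h/2$. Let $h$ and $x$ be the final values of $h_+$ and $x$. Then
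\[
\bar V\sim\begin{cases}
\ind(\omega_2^{h+1+i(p-1)}), & \text{if } v(\Lambda_{h,i-1})<v(x)<v(\Lambda_{h,i}),\\
\mu_\lambda\,\omega^{h-i}\oplus\mu_{\lambda^{-1}}\,\omega^{1+i}\ \text{ with }\lambda=\br{x/\Lambda_{h,i}}, & \text{if } v(x)=v(\Lambda_{h,i}).
\end{cases}
\]
\item[{\rm(2)}] Suppose that $\bar V=\eta\omega\oplus\eta$, so that $\eta=\mu_{\pm1}\omega^b$ with $1\leq b\leq p-1$. Make a run with $h_-=2b-(p-1)$ and $C_h=A_{h,y}A_{h,h-y}$, where now $y=h/2$ if $h/2\equiv b$ mod $(p-1)$, and $y=(h-p-1)/2$ otherwise. Stop before the move at $h$ if $y=h/2$ and $v(x^2/C_h-1)\geq v(w-w_h)$. If the run stops in this way, the extension is tr\`es ramifi\'ee and
\[
\fl(V)=\br{\left(\frac{x^2/C_h-1}{w-w_h}\right)}-2H_{\{h/2\}}.
\]
Otherwise it is peu ramifi\'ee.
\item[{\rm(3)}] Let $r\geq1$. Parts {\rm(1)} and {\rm(2)}, with initial value $h_+=r+p-1$, also hold for $V_{r+2,a_p}$ with $v(\alpha)=v(a_p)<r/2$. They hold for $V_{r+2,\sL}$, with the same $h_+$, on putting $w=(1+p)^s-1$ and $\alpha=p^{r/2}(1+\frac{\sL}{2}(s-r))$ and letting $s\to r$.
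\end{enumerate}
\end{theorem}

In (1) the valuations $v(\Lambda_{h,i})$ increase strictly with $i$. The two ends of the list are read as follows:
\begin{itemize}
\item An inequality involving an undefined $\Lambda_{h,i}$ is omitted.
\item If $h-2i=1$, the reducible case holds for all $v(x)\geq v(\Lambda_{h,i})$, with $\lambda+\lambda^{-1}=\br{x/\Lambda_{h,i}}$. If $h-2i=p$, it holds for all $v(x)\leq v(\Lambda_{h,i})$, with $\lambda+\lambda^{-1}=\br{\Lambda_{h,i}/x}$.
\end{itemize}
For $v(a_p)\geq r/2$ one has $\bar V_{r+2,a_p}=\ind(\omega_2^{r+1})$ by \cite{BLZ}, and this is never of the form $\eta\omega\oplus\eta$. So no irreducible trianguline representation is left out. We do not treat $p=2,3$, and we do not count the lattices defined over a given coefficient field.

In the range of the zig-zag conjecture only one move matters, and we obtain:

\begin{corollary}\label{zigzag}
Let $p\geq5$. The zig-zag conjecture holds for all $t\geq1$ and all $a_p$ of valuation $r_0/2$. The constant $\lambda_i$ (or $\lambda_i+\lambda_i^{-1}$, if $r_0=2i+1$) is the reduction of $\frac{(-1)^i(i+1)}{r_0-r}\binom{r_0-i}{i+1}\frac{c}{p^i}$. If $r_0=2j$, $v(c)=t+j-1$ and $\lambda_{j-1}=\pm1$, then
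\[
\fl(V_{r+2,a_p})=\br{\left(\frac{a_p^2-\binom{r-j}{j}^2p^{r_0}}{p^{r_0+1}(r-r_0)}\right)}-4H_j\ \in\ \fp\cup\{\infty\}.
\]
In the only other case where $\fl$ is defined ($r_0=p-1$, $v(c)=t$, $\lambda_0=\pm1$), it equals $\infty$.
\end{corollary}

The bound on $t$ is optimal, since there are counterexamples with $t=0$ \cite[\S2]{Gha21}.

The proof has three ingredients:
\begin{enumerate}
\item[i)] Following Pa\v{s}k\=unas \cite{Pas10}, we let $\mathrm{GL}_2(\qp)$ act on lifts of injective hulls of Serre weights. If the Fredholm series of $U_p$ for such a module vanishes at $(w,\alpha^{-1})$, the $p$-adic local Langlands correspondence gives $\bar V$. For the Steinberg weight it gives $\fl(V)$.
\item[ii)] We divide the Fredholm coefficients by the ghost coefficients of Bergdall-Pollack \cite{BP19} and bound the polar parts of the quotients. This interpolation, and the use of minors and of a rank bound at classical weights, are ideas from \cite{LTXZ}, applied to the Steinberg weight in \cite{Wan}. We prove the estimates we need directly, for all Serre weights and $p\geq5$.
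\item[iii)] We show that a move at $h$ removes the polar parts at $w_h$, up to a controlled error. At the end of a run only two terms of the Fredholm series are left.
\end{enumerate}

\section{Trianguline representations and Fredholm series}

\subsection{Definitions}

Coefficients lie in the ring of integers $\cO$ of a finite extension of $\qp(\sqrt p)$, which we enlarge freely.

\begin{lemma}\label{lattices}
Let $V$ be absolutely irreducible with $\bar V=\eta_1\oplus\eta_2$. If $\eta_1\neq\eta_2$, the reductions of the stable $\br{\mathbb Z}_p$-lattices are $\bar V$ and one non-split extension in each order. Such an extension is determined by $\bar V$ unless it is an extension of $\eta$ by $\eta\omega$. If $\eta_1=\eta_2$, every self-extension of $\eta_1$ occurs.
\end{lemma}

\begin{proof}
The first case is Ribet's lemma, together with the local Euler characteristic formula. In the second case we may assume $\eta_1=1$. Then $V$ factors through the maximal pro-$p$ quotient of the Galois group, which is free on two generators. Let $N_1,N_2$ be the trace zero parts of their images, and let $(x_1,x_2)$ be a primitive vector. Choose a lattice with trivial reduction, and a basis $e_1,e_2$ of it such that $e_1$ is an eigenvector of $x_1N_1+x_2N_2$. Take the largest $s$ for which $e_1,p^se_2$ span a stable lattice. Its reduction is the non-split extension whose class is orthogonal to $(\bar x_1,\bar x_2)$.
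\end{proof}

Near each irreducible point of the Colmez-Chenevier space, the Galois representations form an analytic family (\cite{Che}, \cite{KL}; see \cite[\S2.2]{Gha22}). A lattice spreads to nearby points without changing its reduction. So $\bar V$ and $\fl(V)$ are locally constant. The outcome of a run is also unchanged by a small perturbation of $(w,\alpha)$; if $x$ becomes $0$, all later moves are right moves, just as for very small $x$. Until \S\ref{classical} we may therefore assume that the derivative of $\kappa$ is not an integer and that $x$ never vanishes.

Let $G=\mathrm{GL}_2(\qp)$ and $K=\mathrm{GL}_2(\zp)$. Let $I\subset K$ consist of the matrices which are lower triangular mod $p$, with pro-$p$ part $I_1$ and Teichm\"uller torus $T$. Put $\Pi=\sm0p10$. Let $B(V)$ be the unitary Banach representation of $G$ attached to $V=V(\kappa,\alpha)$. We use the following known results.
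\begin{enumerate}
\item[(L1)] $B(V)$ is admissible and topologically irreducible. It is the universal unitary completion of the locally analytic principal series in which $g=\sm abcd$ acts by
\[
(g\phi)(z)=\mu_\alpha^{-1}(\det g)\,(\kappa\mu_{\alpha^2})(bz+d)\,\phi\Big(\frac{az+c}{bz+d}\Big)
\]
(\cite{Col10a}, \cite[\S6]{Eme}; see also \cite{LXZ}).
\item[(L2)] If the reduction of $B(V)$ shares a constituent with Breuil's $\pi(a,\lambda,\omega^b)$, then $\bar V$ is $\ind(\omega_2^{a+1})\otimes\omega^b$ if $\lambda=0$, and $(\mu_\lambda\omega^{a+1}\oplus\mu_{\lambda^{-1}})\otimes\omega^b$ otherwise \cite{Ber}.
\item[(L3)] For $0\neq\ell\in\Hom(\qp^*,\fp)$, let $E_\ell$ be Colmez's extension of $1$ by $\mathrm{St}$. It is the middle subquotient of the induction of the self-extension of the trivial character given by $\ell(d/a)$. If $\bar V=\omega\oplus1$, then $B(V)$ has a lattice, unique up to homothety, whose reduction has socle $\mathrm{St}$. This reduction contains $E_\ell$, where $\ell(p)/\ell(1+p)=\fl(V)$. If $\fl(V)\neq\infty$, its $I_1$-invariants form a line (\cite[\S VII.4]{Col10b}, \cite[\S6.2, Lemma 6.18]{Pas15}).
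\end{enumerate}
We twist each representation of $G$ by a character which is trivial mod $p$ and at $p$, so that the central subgroup $p^{\mathbb Z}(1+p\zp)$ acts trivially. All groups are taken modulo this subgroup.

\subsection{Test modules}

Let $\sigma=(a,b)$ denote the Serre weight $\Sym^a\otimes\det^b$, with $0\leq a\leq p-1$, $1\leq b\leq p-1$ and $a+2b\equiv r_0$ mod $(p-1)$. We read $b$ mod $(p-1)$ when convenient. Let $\cI_\sigma$ be the summand of $\mathcal C(K,\cO)$ lifting the injective hull of $\sigma$. Let $\zeta,\zeta'$ be the extreme weights of $\sigma$, and let $\cI_\zeta$ be the continuous induction of $\zeta$ from $T$ to $I$. Then $\cI_\sigma|_I$ is $\cI_\zeta\oplus\cI_{\zeta'}$ if $1\leq a\leq p-2$, and $\cI_\zeta$ otherwise. Conjugation by $\Pi$ gives a bijection $\Pi_0:\cI_\zeta\to\cI_{\zeta'}$.

The group $G$ is the amalgam of $K$ and $I\rtimes\langle\Pi\rangle$ over $I$. So an action of $K$ extends to $G$ once we specify a compatible involution $\Pi$. Put $S=\sum_{j=0}^{p-1}\sm011{-j}$. On the $I_1$-invariant line of a Serre weight, the Hecke operator is $S\Pi$, or $(1+S)\Pi$ if $a=0$. We define four kinds of {\it test modules} for $b\equiv0$, and in general by twisting with $\omega^b\circ\det$.
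\begin{enumerate}
\item[(A)] Let $1\leq a\leq p-2$ and $M=\cI_\sigma$. Let $\Pi$ be a unit multiple of $\Pi_0$ on $\cI_\zeta$, and its inverse on $\cI_{\zeta'}$. The operator $S$ kills $\sigma^{I_1}$ and maps the other eigenline of $\bar M^{I_1}$ onto it. So we get a family $M_{\sigma,\lambda}$, $\lambda\in\cO^*$, with Hecke eigenvalue $\bar\lambda$ on the socle.
\item[(B)] Let $a=0$ and $M_{\sigma,\lambda}=\cI_{(0,b)}\oplus\cI_{(p-1,b)}$, with $\Pi=\Pi_0\otimes\sm\lambda{1-\lambda^2}1{-\lambda}$ for $\lambda\in\cO$. As $S$ acts by $0$ and $-1$ on the two invariant lines, both Hecke eigenvalues are $\bar\lambda$.
\item[(C)] Let $1\leq a\leq p-2$, $\sigma'=(p-1-a,a+b)$ and $M_g=\cI_\sigma\oplus\cI_{\sigma'}$, with $\Pi=\Pi_0\otimes g$ on $\cI_\zeta^{\oplus2}$ for $g\in\mathrm{GL}_2(\cO)$. Up to fixed constants, the Hecke eigenvalues are $\bar g_{11}$ and $\bar g_{11}/\det\bar g$.
\item[(D)] Let $a=p-1$, and let $M^\circ$ be $\cI_\sigma$ with any extension of the action to $G$. Put $M=M^\circ\oplus(M^\circ\otimes\mu_{-1}\circ\det)$.
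\end{enumerate}

\subsection{The operator $U$}

Let $\mathcal A$ be the space of functions in the principal series which are supported on $\zp$. For $\Phi\in\Hom_I(\mathcal A,M[1/p])$, put
\[
(U\Phi)(f)=\sum_{j=0}^{p-1}\sm p0j1^{-1}\Phi\big(f(pz+j)\big).
\]
By Frobenius reciprocity, this space is dual to a sum of $T$-eigenspaces of $\mathcal A$. We write $U$ for the transposed operator as well. In cases (A), (B) and (D), these eigenspaces are spanned by the $z^j$ with $j\equiv b$, and by the $z^j$ with $j\equiv a+b$ mod $(p-1)$. We call these $j$, with repetition, the {\it degrees}.

The blocks of $U$ are integrals, against $\cO$-valued measures on $I$, of the maps $f\mapsto u\cdot f(pz+j)$ with $u\in I$. By \cite[Proposition 3.14]{LWX}, the $(i,j)$ entry of such a map in the basis $\binom zj$ lies in
\begin{equation}\label{LWX}
(p,w)^{\max(0,\,i-\lfloor j/p\rfloor)}\subset\cO[[w]].
\end{equation}
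Projecting each $\binom zj$ to the eigenspace of $z^j$ is an integral unitriangular change of basis, so \eqref{LWX} holds for $U$. Thus $\det(1-XU)\in\cO[[w,X]]$ is entire in $X$ for $v(w)>0$. It depends analytically on $\lambda$ or $g$. If $b\equiv0$, then in cases (A) and (B) we have $\br{\mathrm{tr}\,U}=\bar\lambda$, since modulo the maximal ideal only degree $0$ contributes, and there $U=S\Pi$.

\begin{lemma}\label{zeros}
The series $\det(1-XU)$ vanishes at $(w,\alpha^{-1})$ if and only if $B(V)$ embeds in $M[1/p]$. In cases {\rm(A)--(C)}, $\bar V$ is then given by {\rm(L2)} for one of the weights in the socle of $\bar M$ and its Hecke eigenvalue.
\end{lemma}

\begin{proof}
The balls of $\mathbb P^1(\qp)$ are the translates of $\zp$, whose stabilizer is $I$. So $\Phi$ extends equivariantly to functions supported on any one ball. The equation $U\Phi=\alpha\Phi$ says that this extension is additive when a ball is cut into its $p$ maximal sub-balls. Hence eigenvectors are the same as $G$-maps from the principal series, and (L1) applies. Given an embedding, the reduction of $B(V)\cap M$ lies in $\bar M$. Apply (L2) to an irreducible subrepresentation of it.
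\end{proof}

\begin{lemma}\label{classic}
Let $M$ be of kind {\rm(A)}, {\rm(B)} or {\rm(D)}, and let $w=w_r$ with $r\geq0$. In the basis $z^j$, a row of $U$ of degree $i$ is divisible by $p^i$. The span $\mathcal P$ of the degrees $\leq r$ is $U$-stable.
\begin{enumerate}
\item[{\rm(a)}] If $r\equiv r_0$, then $U=p^{r/2}(\mathrm{Tr}-1)\Pi$ on $\mathcal P^*$. Here $\mathrm{Tr}$ is $p+1$ times a projector onto $\Hom_K(\Sym^r,M[1/p])$, and $\Pi$ is an involution of trace zero which is integral in the basis $p^{j/2}z^j$.
\item[{\rm(b)}] If $r\not\equiv r_0$, the eigenvalues of $U$ on $\mathcal P$ for $M$ and for its twist of weight $(a,r-a-b)$ correspond under $\alpha\mapsto p^{r+1}/\alpha$.
\item[{\rm(c)}] Modulo $\mathcal P$, $U$ is $p^{r+1}$ times the operator $U$ at $w_{-r-2}$ for the twist of weight $(a,b-r-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statements are clear from the description of the blocks. The space $\mathcal P^*$ is an eigenspace for $I$ in the smooth part of $\Hom(\Sym^r,M[1/p])$, and there $U=p^{r/2}S\Pi$. In (a), $1+S$ is the trace from $I$ to $K$. The lattice spanned by the $p^{j/2}z^j$ in $\Sym^r$ is stable under $I$ and $\Pi$, and $\Pi$ has trace zero by the construction of $M$. In (b), $\Pi$ exchanges our eigenspace with the one for the twist, and $S^2=p$ on both. For (c), apply $(d/dz)^{r+1}$.
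\end{proof}

\section{Ghost coefficients}

In this section and the next, $M$ is of kind (A), (B) or (D). We write $\doteq$ for equality up to a constant unit.

\subsection{Definitions}

We distinguish two cases, and put
\[
(h_1,i_1)=\begin{cases}(a+2b,\ b-1) & \text{if } a+b\leq p-2\quad\text{(case I)},\\
(a+2b-p+1,\ a+b-p+1) & \text{if } a+b\geq p-1\quad\text{(case II)}.\end{cases}
\]
For $n\in\mathbb Z$, let $(h_{n+1},i_{n+1})=(h_n+p-1,\,h_n-i_n-1)$. Put $W_n=w_{h_n}$, $d^{(n)}=h_n-2i_n$ and $m_n=h_n+i_n(p-1)$. Then
\[
d^{(n)}+d^{(n+1)}=p+1,\qquad m_{n+2}=m_n+p^2-1,\qquad m_{k+l}+m_{k+1-l}=(p+1)h_k.
\]
For $a\leq p-2$ we have $1\leq d^{(n)}\leq p$. For $a=p-1$ we have $d^{(n)}=0$ for odd $n$. The $m_n$ with $n\geq1$ list the positive integers congruent to $m^*=a+2+(b-1)(p+1)$, and those congruent to $pm^*$, mod $(p^2-1)$.

By Wilson's theorem, the value of \eqref{A} at $w_h$ is $p^N\{N\}!$ times an element of $1+p\zp$. Since $(d-1)!(p-d)!\equiv(-1)^d$ mod $p$, we can rescale the functions $\Lambda_n=\Lambda_{h_n,i_n}$, $n\geq1$, by elements of $1+p\zp$ so that
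\begin{equation}\label{dual}
(\Lambda_k\Lambda_{k+1})(W_k)=-p^{h_k}\qquad(k\geq1).
\end{equation}
For $a=p-1$, replace the constant in \eqref{Lambda} by any units for which \eqref{dual} holds. Put $g_n=\Lambda_1\cdots\Lambda_n$, and $\Lambda_n=g_n=1$ for $n\leq0$.

The function $\Lambda_n$ has a simple zero at $W_k$ if $k\geq n$ and $h_k\leq m_n$, and a simple pole if $k<n$ and $m_n\leq ph_k$. Let $2N_k$ be the number of $m_n$ in $[h_k,ph_k]$. It follows that $g_n$ is a unit of $\zp[[w]]$ times $\prod_{k\geq1}(w-W_k)^{\max(0,N_k-|n-k|)}$.

Let $\iota=0$ if $b<p-1$, let $\iota=1$ if $a<b=p-1$, and let $\iota=2$ if $a=b=p-1$. Write
\[
F(w,X)=X^{-\iota}\det(1-XU)=\sum_{n\geq-\iota}c_n(w)X^n.
\]
A {\it minor of index $n$} is a minor of $U$ of size $n+\iota$ in the basis $p^{j/2}z^j$.

\begin{lemma}\label{input}
{\rm(a)} For $k\geq1$, $F$ vanishes to order at least $N_k$ at $(W_k,\pm p^{-h_k/2})$. Moreover, $U(W_k)$ is the sum of a matrix of rank at most $k+\iota-N_k$ and a matrix divisible by $p^{h_k/2}$.

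{\rm(b)} On the disc $v(w)\geq1$, minors of index $n$ have valuation at least $\deg g_n-O(\log^2n)$.
\end{lemma}

\begin{proof}
(a) There are $2(k+\iota)$ degrees up to $h_k$. On listing weights, one sees that the multiplicity of a Serre weight in the socle of $\bar M$ equals the multiplicity in it of the character $\zeta$ of $T$, minus that of the character $z\mapsto z^{m^*}$ of $\mathbb F_{p^2}^*$. For $\Sym^{h_k}$, these two multiplicities are $k+\iota$ and $N_k$. So $\mathrm{Tr}$ has rank $k+\iota-N_k$. By Lemma~\ref{classic}, both eigenspaces of $U(W_k)$ for $\pm p^{h_k/2}$ have dimension at least $N_k$. In a basis beginning with these eigenvectors, $N_k$ columns of $1-XU$ vanish at the point in question. This proves the first claim. The second follows because the $(i,j)$ entry of $U(W_k)$ is divisible by $p^{(i+j)/2}$.

(b) We may use the basis obtained by projecting the $p^{j/2}j!\binom zj$, as it spans the same lattice. By \eqref{LWX}, the $(i,j)$ entry then has valuation at least
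\[
\big(i/2-v(i!)\big)+\big(j/2+v(j!)-\lfloor j/p\rfloor\big).
\]
Each bracket is an increasing linear function plus a logarithmic error. Replacing an initial segment of degrees by another set therefore lowers its sum in only $O(\log n)$ exchanges, by $O(\log n)$ each. Number the degrees $j_{1-\iota}\leq j_{2-\iota}\leq\cdots$. For $n$ of one parity we have $(j_n,j_{n+1})=(i_n,i_{n+1}+1)$. Since $\deg\Lambda_n=i_n+1-\lfloor(i_{n+1}+1)/p\rfloor$, summing in pairs gives $\deg g_n=\sum_{\nu\leq n}(j_\nu-\lfloor j_\nu/p\rfloor)+O(1)$.
\end{proof}

\subsection{Expansions at a classical weight}

Fix $k\geq0$ with $h=h_k>0$. Let $C_h=A_{h,y}A_{h,h-y}$ be as in Theorem~\ref{main}(1) if $a\leq p-2$, and as in Theorem~\ref{main}(2) if $a=p-1$. In the latter case we assume $k\geq1$. Put $\ep=w-W_k$, $[j]=\langle h+j(p-1)\rangle$ and $\beta=\sqrt{C_h}$, with $\beta(W_k)=p^{h/2}$. For $l\geq1$, put
\[
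\rho_l=\frac{\ep\Lambda_{k+l}}{\beta},\qquad \rho_{-l}=\frac{\ep\beta}{\Lambda_{k+1-l}},\qquad P_{\pm l}=\rho_{\pm1}\cdots\rho_{\pm l},\qquad P_0=1.
\]
With $Z=\beta X$ and $\phi_n=c_n/g_n$, we have
\[
\frac{F}{g_kX^k}=\sum_l\psi_lZ^l,\qquad\text{where }\ \psi_l=\phi_{k+l}P_l\,\ep^{-|l|}.
\]
Let $\psi_{l,L}$ be the coefficient of $\ep^{-L}$ in $\psi_l$. It is zero for $L>N_k$. By Lemma~\ref{input}(a),
\begin{equation}\label{div}
\Psi_L(Z)=\sum_l\psi_{l,L}Z^l\quad\text{is divisible by}\quad(Z^2-1)^L\qquad(L\geq1).
\end{equation}
The Gauss norm of a series divisible by $(Z^2-1)^L$ is attained outside any given set of $2L$ consecutive exponents, as one sees by reducing it.

Put $d_l=(l-1)(p+1)+d^{(k+l-1)}$, and let $I_l$ be the set of integers in $(\frac{h-d_l}2,\frac{h+d_l}2]$. Define
\[
T_l=1+\max_{j\in I_l}v(j),\qquad \gamma_l=\frac{d_l}{2}-2l+1,\qquad\Gamma(L,l)=\sum_{L<i\leq|l|}\gamma_i,
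\]
with $T_1=1$ if $d_1=0$. The $T_l$ are non-decreasing, they are finite exactly for $l\leq N_k$, and $T_l\geq1+\lfloor\log_pd_l\rfloor$. Since $p\geq5$,
\begin{equation}\label{gamma}
\gamma_l\geq l-2+\frac{d^{(k+l-1)}}2,\qquad
\Gamma(L,l)\geq\sum_{L<i\leq|l|}\Big(i-\frac12\Big)+\frac{d^{(k+L)}-d^{(k+l)}}4.
\end{equation}

\begin{lemma}\label{rho}
Let $\theta=v(\ep)$, and suppose that $v(w-W_n)\leq\theta$ for all $n\geq1$ strictly between $k$ and $k\pm l$. Then $v(\rho_{\pm l})\geq\gamma_l+\min(\theta,T_l)$ if $\theta\geq1$, and $v(\rho_{\pm l})\geq\theta(\gamma_l+1)$ if $\theta<1$. For $l\leq N_k$, the functions $\rho_l$ and $\rho_{-l}$ are analytic, with the same constant valuation, on $v(\ep)>T_l$.
\end{lemma}

\begin{proof}
Cut $I_l$ into $I^-$, $I^0=(y,h-y]$ and $I^+$, in increasing order. Since $m_{k+l}$ and $m_{k+1-l}$ equal $h+\frac{h\pm d_l}2(p-1)$, we have
\begin{equation}\label{rhoformula}
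\rho_{\pm l}\doteq\frac{\ep}{[0]}\Big(\prod_{j\in I^0}[j]\prod_{pj\in I^0}[-j]\Big)^{1/2}\,
\frac{\prod_{j\in I^\pm}[j]\ \prod_{pj\in I^\mp}[-j]}{\prod_{0<j<l}[\pm j]^2},
\end{equation}
except for $\rho_{-l}$ with $l>k$. This gives analyticity and the case $\theta<1$. The two valuations at $W_k$ agree because \eqref{A} has valuation $N$ there.

Let $\theta\geq1$. Then $v([j])\geq1+x(j)$, where $x(j)=\min(\theta-1,v(j))$, with equality in the denominator. The terms $1$, taken over the denominator and the factors $[j]$ of the numerator, add up to $\gamma_l+1$. Choose $j_0\in I_l$ of maximal valuation. Wherever $j_0$ lies, the factors $[j_0]$ and $[-j_0/p]$ contribute a further $x(j_0)=\min(\theta,T_l)-1$.

It remains to compensate for $2\sum_{0<j<l}x(j)$. As $|I^\pm|\geq(l-2)(p+1)/2$, the set $I^\pm\setminus\{j_0\}$ contains at least $\lfloor3(l-2)/p^e\rfloor-1$ multiples of $p^e$, for $e\geq1$. If $l-1>p^e$, this is at least $2\lfloor(l-1)/p^e\rfloor$. If $l-1=p^e$ it falls short by one. But then the product over $pj\in I^\mp$ has at least two factors, and one of them has not been used.

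The excluded case arises only for $k<l\leq k+\iota$. Then $\rho_{-l}=\ep\beta$ and $\gamma_l\leq h/2-k$. Pairing $[pj]$ with $[-j]$ gives
\begin{equation}\label{Cbound}
v(C_h)\geq\theta_0\,(h-\lfloor h/p\rfloor)
\end{equation}
whenever $w$ is no closer to a pole of $C_h$ than to $w_h$. This suffices, since $\lfloor h/p\rfloor\leq k$.
\end{proof}

For $L\leq N_k$, put $\Delta_L=v(P_{\pm L}(W_k))$. Then $\Delta_L-\Delta_{L-1}\geq\gamma_L+T_L$.

Now let $c$ be any analytic function on $v(w)\geq1$, and let $n=k+l$. The function $c/g_n$ is the sum of an analytic function and of its polar parts $\sum_{e\geq1}a_e(w-W_{k'})^{-e}$. We call these summands its {\it pieces}. For a polar piece put $j=k'-k$ and $q=|n-k'|$. For the analytic piece put $j=q=0$. The {\it size} $s$ of the analytic piece is its Gauss valuation. The size of a polar piece is the largest $s$ such that
\[
v(a_e)\geq e\,T'_{q+1}+\Omega(q,e)+s\ \text{ for all }e,\qquad\text{where }\ \Omega(q,e)=\frac25\sum_{i=1}^e(q+i)
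\]
and $T'$ denotes $T$ formed at $k'$. Put $u=\lfloor\log_p\max(1,|l|,|j|)\rfloor$ and $\loss(l)=\frac12\max(0,|l|-3)$. Let $\Sigma=0$ for the analytic piece, $\Sigma=-\frac25$ for the polar piece at $W_k$, and $\Sigma=\max_{e\geq1}(e\,v(j)-\Omega(q,e))$ otherwise. For $0\leq L\leq|l|$, define the {\it gain} of the piece by
\[
\mathcal G=\Gamma(L,l)-\Xi-\Sigma+s,\qquad\text{where }\ \Xi=\sum_{L<i\leq|l|}\max(0,1+u-T_i).
\]

\begin{lemma}\label{piece}
{\rm(a)} Let $L\leq N_k$ and $\tau=\max(T_{L+1},1+u)$; if $T_{L+1}=\infty$, let $\tau$ be any large number. The product of the piece with $P_l\ep^{-|l|}$ has a Laurent expansion on $v(\ep)>\tau$, in which the coefficient of $\ep^{-L'}$ has valuation at least $\Delta_L+(L'-L)\tau+\mathcal G$, for all $L'\in\mathbb Z$.

{\rm(b)} We have $\Xi+\Sigma\leq\loss(l)$ if $L\geq1$. Passing from $L=1$ to $L=0$ increases $\Xi$ by at most $\loss(l)+q/2$. A polar piece with $|l|\leq2$ or $q\geq|j|$ has $\Sigma\leq-\frac25$.
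\end{lemma}

\begin{proof}
(a) Use the Gauss valuation of radius $\tau$. The first $L$ factors of $P_l$ give $\Delta_L$. By Lemma~\ref{rho}, each later factor $\rho_{\pm i}/\ep$ gives at least $\gamma_i-\max(0,\tau-T_i)$. The piece gives at least $s-\Sigma$. For the polar piece at $W_k$, this uses $\tau\leq T_{|l|+1}$.

(b) Note that $|l|+q\geq p^u$ if $u\geq1$. The number of $i\geq2$ with $d_i<p^e$ is at most $p^e/(p+1)$. So for $L\geq1$ we have $\Xi=0$ if $u\leq1$, and $\Xi\leq\frac5{24}p^u$ in general. This settles the case $j=0$.

Let $j\neq0$. If $u\leq1$, then $\Sigma<0$ unless $v(j)=1$ and $q\leq1$. In that case $\Sigma=\frac45$ and $|l|\geq5$, or $\Sigma=\frac15$ and $|l|\geq4$. If $u\geq2$, put $N=|l|+q\geq25$, so that $u\leq\frac2{25}N$ and $\frac54u^2\leq\frac15N$. When $q\geq\frac52u-1$, we have $\Sigma\leq u-\frac25(q+1)$, and hence $\Xi+\Sigma\leq\frac25|l|-3$. Otherwise $q\leq N/5$ and $\Sigma\leq\frac54u^2-\frac25q$, and hence $\Xi+\Sigma\leq\frac{49}{120}N-\frac25q\leq\frac12(N-q-3)$.

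The term $i=1$ of $\Xi$ is at most $u$, and $u\leq\frac12(5^u-3)\leq\loss(l)+q/2$ for $u\geq1$. In the last claim $v(j)\leq\frac25q$, so the maximum defining $\Sigma$ occurs at $e=1$.
\end{proof}

\subsection{The polar parts are small}

Let $f_n$ be the analytic piece of $\phi_n$. By Weierstrass division, $f_n\in\cO[[w]]$.

\begin{proposition}\label{structure}
Every polar piece of $\phi_n$ has size at least $\frac45+\frac q2$. For $k\geq1$,
\begin{equation}\label{step}
f_{k+1}-f_{k-1}=c^\circ_k+(w-W_k)\,\mathfrak q_k,\qquad\text{with } c_k^\circ\in\cO,\quad v(c_k^\circ)\geq\tfrac65,\quad \mathfrak q_k\in\cO[[w]].
\end{equation}
If $N_k\geq2$, then also
\begin{equation}\label{steptwo}
v\big((f_{k+2}P_2-f_{k-2}P_{-2})(W_k)\big)\geq\Delta_2+\tfrac65.
\end{equation}
\end{proposition}

\begin{proof}
For $|l|>q$, put $D(q,l)=\sum_{q<i\leq|l|}(\frac35i-\frac12)-\loss(l)$. Then $D(q,l)\geq|l|/10$, and $D(q,l)\geq\frac45+\frac q2$ if $|l|\geq q+2$.

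We first record a general estimate. Let $n=k+l_0$ and $q=|l_0|<N_k$. Suppose that for each $L>q$, the coefficient $\psi_{l_0,L}$ is bounded in absolute value by the supremum of certain $\psi_{l,L}$ with $|l|\geq L$, formed from functions whose pieces have size at least $\nu_{k+l}$. The $e$-th Taylor coefficient of $1/P_{l_0}$ has valuation at least $-\Delta_q-eT_{q+1}$. So the polar coefficients at $W_k$ satisfy
\[
v(a_e)\geq eT_{q+1}+\min_{L\geq q+e}\big(\Gamma(q,L)+v(\psi_{l_0,L})-\Delta_L\big).
\]
By Lemma~\ref{piece} and \eqref{gamma}, this polar piece has size at least
\begin{equation}\label{rec}
\inf_l\Big(\nu_{k+l}+D(q,l)+\tfrac14(d^{(n)}-d^{(k+l)})\Big).
\end{equation}

We apply this first to minors. By Lemma~\ref{input}(a), $U/\beta=U_1+U_2$, where $U_2$ is constant and integral, and $U_1(W_k)$ has rank at most $k+\iota-N_k$. Expand a minor of $U/\beta$ in minors of $U_1$. Those of index greater than $k-L$ vanish to order greater than $N_k-L$, so they do not contribute to $\psi_{l_0,L}$. Expand the others back in minors of $U/\beta$. Thus \eqref{rec} applies, and it involves only minors of index $k+l\leq k-L<n$. By Lemma~\ref{input}(b), the analytic pieces have size at least $-O(\log^2n)$. The terms $d^{(n)}/4$ telescope, so by induction the same bound holds for all pieces of all minors of index $n$. Hence it holds for $c_n$.

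Now let $\nu_n$ be the least size of a piece of $\phi_n$. The even and odd parts of $\Psi_L$ both satisfy \eqref{div}. So \eqref{rec} applies with $l\equiv l_0$ mod $2$, and its last term vanishes. Let $0<\delta\leq\frac1{40}$. By the previous paragraph, $\nu=\inf_n(\nu_n+\delta(n+\iota))$ is finite. As $|k+l-n|\leq2|l|$, a polar piece of $\phi_n$ has size at least $\nu+\frac1{20}-\delta(n+\iota)$. Analytic pieces have size at least $0$. Therefore $\nu\geq0$. Letting $\delta\to0$ gives $\nu_n\geq0$ for all $n$. A last application of \eqref{rec}, in which $|l|\geq q+2$, proves the first claim.

Let $L=1$ or $2$. Apply \eqref{div} to the part of $\Psi_L-\psi_{-L,L}(Z^{-1}-Z)^L$ with exponents congruent to $L$ mod $2$. Its coefficients with $|l|\geq L+2$ have valuation at least $\Delta_L+4$. Hence so does $\psi_{L,L}-(-1)^L\psi_{-L,L}$. By Lemma~\ref{piece}, the contribution of the polar pieces to $\psi_{\pm L,L}$ has valuation at least $\Delta_L+\frac65$. This gives \eqref{steptwo}. It also gives \eqref{step}, since $\rho_1(W_k)=-\rho_{-1}(W_k)$ by \eqref{dual}.
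\end{proof}

In particular, the residue $\bar f_n\in\fp$ depends only on the parity of $n\geq0$.

\section{The effect of a move}

Consider a stage $(h_-,h_+,x)$ of a run. The {\it walls} are the index of $h_+$ and, once a right move has been made, the index of $h_-$. Let $J$ be the set of $n\geq-\iota$ which do not lie beyond a wall. Let $\phi_n^J$ be the sum of $f_n$ and the polar pieces of $\phi_n$ at those $W_{k'}$ with $h_-<h_{k'}<h_+$. Put
\[
\delta_n=\tfrac12\max(0,d^{(n)}-p+1),\qquad \eta_J(n)=\theta_0\big(\delta_n+\max(\tfrac15,\tfrac12\mathrm{dist}(n,\text{walls}))\big),
\]
except that $\eta_J(n)=0$ if $n$ is a wall with $d^{(n)}=0$. Finally, put
\[
F^J(x)=\sum_{n\in J}\phi_n^J(w)g_n(w)x^{-n},\qquad \cE^J(x)=\min_{n\in J}\big(\eta_J(n)+v(g_n(w)x^{-n})\big).
\]

\begin{proposition}\label{move}
At every stage, $F(w,\alpha^{-1})=Q\cdot\big(F^J(x)+O(p^{\cE^J(x)})\big)$, where $Q\neq0$ depends only on $\sigma$ and the run, and not on $M$.
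\end{proposition}

\begin{proof}
{\it The start.} Let $h_+=h_{n_0}$ and $Q=1$. The index $n=0$ shows that $\cE^J\leq\theta_0(n_0/2+1)$. Every omitted piece belongs to some $\phi_n$ with $m_n\geq h_+$, and its contribution has valuation at least $\theta_0\deg g_n-nv(\alpha)$. Since $m_n\leq(p^2-1)n$, such an $n$ satisfies $n\geq2(p+v(\alpha)/\theta_0)$ and $n_0\leq(p+1)n$. Also $\deg\Lambda_n\geq\frac15(4i_n-1)$ and $i_n\geq2n-\frac92$, so $\deg g_n\geq n(\frac45n-3)$. Hence
\begin{equation}\label{start}
\theta_0\deg g_n-nv(\alpha)>\theta_0(n_0/2+1)\qquad\text{whenever } m_n\geq h_+,
\end{equation}
as required.

Now consider a left move at $h_k$, taking $(J,x)$ to $(J',x')$. A right move is treated in the same way, with $l$ and $Z$ replaced by $-l$ and $Z^{-1}$. Put $\theta=v(\ep)$, $Z=\beta/x$ and $Y=Z^{-1}-Z=x'/\beta$, so that $|Z|\leq1$. If $\theta\leq T_1$, either square root $\beta$ may be used. We multiply $Q$ by $(x'/x)^k$.

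By the choice of $k$, Lemma~\ref{rho} applies whenever $k+l\in J$. Moreover $w$ is at least as close to the weight of a wall as to $W_k$. So the walls are at distance at least $p^e$ from $k$, where $e=\lceil\theta\rceil-1$.

\smallskip
{\it The old error.} We claim that
\begin{equation}\label{old}
\eta_J(k+l)+v(P_l\ep^{-|l|})\geq\theta_0(\delta_k+\tfrac15)\qquad(k+l\in J).
\end{equation}
Indeed, $v(P_l\ep^{-|l|})\geq\theta_0(\Gamma(0,l)-|l|e)$, and $\delta_{k+l}+\Gamma(0,l)\geq\delta_k+\lfloor l^2/2\rfloor$ by \eqref{gamma}. This suffices if $e=0$, since at a wall with $d^{(k+l)}=0$ one has $\Gamma(0,l)\geq\delta_k+1$. If $e\geq1$, use $\lfloor l^2/2\rfloor-|l|e+\frac12(5^e-|l|)\geq1$.

By \eqref{old}, the old error at $k+l$ is absorbed by the new error at $k$ if $l\geq0$ or $|Z|=1$. In the remaining case $|x'|=|x|$, and it is absorbed by the new error at $k+l$. So $v(Q)+\cE^J(x)$ does not increase.

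\smallskip
{\it The new error.} Put $u_l=\phi^J_{k+l}P_l\ep^{-|l|}$ and $u'_L=\phi^{J'}_{k-L}P_{-L}\ep^{-L}$, evaluated at $w$, and let them be zero outside $J$ and $J'$. Put $\eta_L=\delta_{k-L}+\max(\frac15,\frac L2)$. Write $O_L$ for any quantity of valuation at least $\theta_0\eta_L+v(P_{-L}\ep^{-L})$. It suffices to prove that
\begin{equation}\label{goal}
\sum_lu_lZ^l=\sum_{L\geq0}(u'_L+O_L)Y^L-\begin{cases}\rho_{-1}\mathfrak q_kZ&\text{if } d^{(k)}\leq2,\\0&\text{otherwise,}\end{cases}
\end{equation}
where $k-L$ runs over $J'$. The last term is an allowed error, since $v(\rho_{-1})\geq\theta_0d^{(k)}/2$.

We first arrange that
\begin{equation}\label{gain}
\mathcal G\geq\eta_L\quad\text{for all pieces with } |l|>L, \text{ and for polar pieces with } l=-L,\ j\geq0.
\end{equation}
Pieces of the second kind have $q\geq\max(j,L)$, so $\mathcal G\geq\frac65+\frac L2$. For the first kind, Lemma~\ref{piece}(b) and Proposition~\ref{structure} give $\mathcal G\geq\Gamma(L,l)-\loss(l)$ if $L\geq1$, and $\mathcal G\geq\Gamma(0,l)-2\,\loss(l)$ if $L=0$. These bounds are non-decreasing in $|l|$. By \eqref{gamma}, at $|l|=L+1$ they are at least $\frac d2-1$, $\frac d2$ and $\frac{d+L}2$ for $L=0$, $L=1$ and $L\geq2$ respectively, where $d=d^{(k-L)}$. For $L\leq1$ and $|l|=L+2$ they are at least $2$. So \eqref{gain} holds with two exceptions.

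The first is $(L,|l|)=(0,1)$ with $d^{(k)}\leq2$. Here polar pieces still have $\mathcal G\geq\gamma_1+\frac65\geq\frac15$. Also $C_h=-\Lambda_k\Lambda_{k+1}$, so $\rho_1=-\rho_{-1}$. Subtract $\rho_{-1}(f_{k-1}Y/\ep-\mathfrak q_kZ)$ from $\sum\psi_lZ^l$ and from both sides of \eqref{goal}. This preserves \eqref{div} and removes the last term of \eqref{goal}. By \eqref{step}, the analytic pieces for $l=-1,1$ become $0$ and $c_k^\circ$, which satisfy \eqref{gain}.

The second is $(L,|l|)=(1,2)$ with $d^{(k)}=p+1$. It is needed below only if $\theta>T_1=T_2\geq2$. Polar pieces have $\mathcal G\geq\frac45$, which is enough. By \eqref{rhoformula}, the functions $P_{\pm2}/\rho_{-1}^2$ are constant on $v(\ep)\geq2$, up to factors $1+O(p)$. Let $\varpi$ be the constant multiple of $\rho_{-1}^2\ep^{-2}$ with the same leading coefficient as $f_{k-2}P_{-2}\ep^{-2}$, and subtract $\varpi Y^2$ in the same way. By \eqref{steptwo}, the analytic pieces for $l=\pm2$ become divisible by $p$ on $v(\ep)\geq2$, so their gain increases by $1$. The new term $2\varpi$ of $\psi_0$ obeys Lemma~\ref{piece}(a) with $L=0$ and gain $\Gamma(0,2)\geq2$. We count it with the polar piece at $W_k$.

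Let $L_0$ be the number of $L\geq1$ with $T_L<\theta$. Then $k\pm L_0\in J$, and $v(P_{\pm L}(w))=\Delta_L$ for $L\leq L_0$. A piece of $\phi^J_{k+l}$ with $j\neq0$ has valuation at least $s-\Sigma$ at $w$, because $v(w-W_{k+j})\leq1+v(j)$. The same holds for the polar piece at $W_k$ if $|l|\geq L_0$. If $\theta<1$, every polar piece has valuation at least $\frac65+\frac q2$. Since $v(\rho_{\pm i}/\ep)\geq\theta_0\gamma_i$ for $i>L_0$, \eqref{gain} gives:
\begin{enumerate}
\item[(a)] For $L\geq L_0$ we have $u_{-L}=u'_L+O_L$, and $u'_{L'}=O_L$ for $L'\geq L+2$. For $L'>L_0$ we have $u_{\pm L'}=O_{L_0}$ and $u'_{L'}=O_{L_0}$.
\end{enumerate}
Suppose that $L_0\geq1$, and put $q_L=\psi_{-L,L}\ep^{-L}$. We have three more estimates.
\begin{enumerate}
\item[(b)] For $1\leq L\leq L_0$, $\ep^{-L}\Psi_L(Z)=Y^L(q_L+R_L(Z))$, where the Laurent series $R_L$ has coefficients $O_L$. For $L>L_0$, $\ep^{-L}\Psi_L(Z)=Y^LR_L(Z)$, where $R_L$ has coefficients $O_{L_0}$.
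\item[(c)] Let $0\leq L\leq L_0$. For $|l|>L$, we have $u_l=\sum_{L'>L}\psi_{l,L'}\ep^{-L'}+O_L$. For $l=-L$, the same holds with $u_{-L}-u'_L$ on the left.
\item[(d)] For $1\leq L\leq L_0$, we have $u'_L=q_L+O_L+O_{L-1}$.
\end{enumerate}
For (b), Lemma~\ref{piece}(a) and \eqref{gain} bound the coefficients with exponents outside $(-L,L]$, and \eqref{div} bounds the rest. For (c), take one piece at a time, with $\tau$ as in Lemma~\ref{piece}. If $\theta>\tau$, then $|l|,|j|<p^e$, so the piece occurs in $u_l$. Its Laurent series converges at $w$, and the terms with $L'\leq L$ are $O_L$. If $\theta\leq\tau$, the terms with $L'>L$ are $O_L$. So is the value at $w$, if the piece occurs in $u_l$, by Lemma~\ref{rho} and the bounds above. When $l=-L$, the pieces not covered by \eqref{gain} contribute to neither side. Finally, (d) follows by comparing (c) for $l=-L$ at the levels $L$ and $L-1$.

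We can now prove \eqref{goal}. If $|Z|=1$, then $|Y|\leq1$, and (c) with $L=0$ gives
\[
\sum_lu_lZ^l=u_0'+\sum_{L\geq1}\ep^{-L}\Psi_L(Z)+O_0.
\]
Now apply (b), (d) and (a). If $|Z|<1$, then $|Y|=|Z|^{-1}$, and we compare the coefficients of $Z^l$ in $\sum u_lZ^l$ and $\sum u'_{L'}Y^{L'}$. Put $L=\max(0,-l)$. The two coefficients differ by terms $O_{L'}$ with $L'\geq L$. This follows from (a) if $L\geq L_0$, and from (c), (b), (d) and (a) if $L<L_0$. Since $|Z^l|\leq|Y|^{L'}$, we are done. When $L_0=0$, both cases follow from (a) alone.
\end{proof}

Every run that is not stopped contains a left move. Otherwise $|x|=|\alpha|$ and $|Q|=1$ throughout, and the final value of $\cE^J$ would exceed the initial one, by \eqref{start}.

\section{Unramified constants}

\begin{proposition}\label{constants}
Let $a\leq p-2$ and $M=M_{\sigma,\lambda}$. In case I, $(\bar f_0,\bar f_1)=(1,-\bar\lambda)$. In case II, $(\bar f_0,\bar f_1)$ is $(1,-\varrho/\bar\lambda)$ if $b<p-1$, and $(-\bar\lambda,\varrho)$ if $b=p-1$. Here $\varrho=1$ if $a<p-2$, and $\varrho=1+\bar\lambda^2$ if $a=p-2$.
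\end{proposition}

\begin{proof}
The value of $\bar f_0$ is clear, as $c_0$ is $1$ or $-\mathrm{tr}\,U$. Write $\approx$ for equality up to a factor with residue $1$. We evaluate $c_1/\Lambda_1$ at a weight $w_r$ whose distance to each zero of $\Lambda_1$ is $|p|$. There it reduces to $\bar f_1$, by Proposition~\ref{structure}.

In case II, take $r=i_1$. Formula \eqref{Lambda} gives $\Lambda_1(w_r)\approx p^{r+1}$. The least degree greater than $r$ is $b$. So the trace of $U$ modulo $\mathcal P$ is $O(p^{r+2})$ if $a<p-2$, and is $\approx p^{r+1}\lambda$ if $a=p-2$, by Lemma~\ref{classic}(c). If $b<p-1$, then $\mathcal P$ is a line, and Lemma~\ref{classic}(b) compares it with the degree $0$ line for the weight $(a,0)$. So the eigenvalue on $\mathcal P$ is $\approx p^{r+1}/\lambda$. If $b=p-1$, then $\mathcal P$ is a plane and $\mathrm{Tr}$ has rank one. So $U$ has determinant $p^{r+1}$ on $\mathcal P$, and its trace reduces to $\bar\lambda$. Both formulas follow.

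In case I, take $r=b$ and put $a'=p-1-a$. Then $\Lambda_1(w_b)\approx p^ba'/(a'-b)$. Lemma~\ref{classic}(b) compares $\mathcal P$, which is a line if $a>0$ and a plane if $a=0$, with its analogue for the weight $(a,a')$. That weight is in case II, so its coefficients satisfy $c_0'/c_1'\equiv-\lambda/\Lambda_{a',0}(w_b)$ up to terms of valuation greater than $-1$. Here $\Lambda_{a',0}(w_b)\approx p(a'-b)/a'$. In both dimensions, the comparison gives $c_1\equiv p^{b+1}c_0'/c_1'$ up to terms of valuation greater than $b$. So $\bar f_1=-\bar\lambda$.
\end{proof}

\section{Proof of zig-zag in all slopes}

We prove Theorem~\ref{main}(1). Let $a\leq p-2$, and let the run end with $h=h_n$. If $n\geq1$, then by Proposition~\ref{move} a constant multiple of the analytic function $\lambda\mapsto F(w,\alpha^{-1})$ reduces to $\bar f_{n-1}\,\br{x/\Lambda_n}+\bar f_n$, or to $\bar f_{n-1}$ if $v(x)<v(\Lambda_n)$. If $n=0$, it reduces to $\bar f_0$. (An index $-1$ in $J$ is negligible, since $v(x)>0$.)

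Put $\xi_i=\br{x/\Lambda_{h,i}}\in\fp\cup\{\infty\}$ and $d=h-2i$. The pair $(h,i)$ occurs in the sequence $(h_n,i_n)$ of the weights
\[
\sigma_i^-=(d-2,\ i+1)\quad(\text{if } d\geq2),\qquad \sigma_i^+=(p-1-d,\ h-i)\quad(\text{if } d\leq p-1).
\]
For $n=1$ these are cases I and II, and passing to the next pair exchanges them. Put $\lambda_\sigma=\xi_i$ for $\sigma=\sigma_i^-$, and $\lambda_\sigma=\xi_i^{-1}$ for $\sigma=\sigma_i^+$. If $\lambda_\sigma\neq\infty$, Proposition~\ref{constants} shows that the reduced function is proportional to
\begin{equation}\label{reduced}
\lambda^{e_\sigma-1}(\lambda-\lambda_\sigma\varrho),
\end{equation}
where $e_\sigma=1$ in case I or if $b=p-1$, and $e_\sigma=0$ otherwise. If $h\leq p-2$, the weight $\sigma=(h,p-1)$ has $n=0$, and \eqref{reduced} holds with $\lambda_\sigma=0$. We call this weight $\sigma_{-1}^-$.

A zero of \eqref{reduced} lifts to a zero of $F$, and Lemma~\ref{zeros} then gives $\bar V$. This proves all the reducible cases. It also proves the irreducible case at an end of the list with $d=2$ or $d=p-1$. Indeed, there $\lambda_\sigma=0$ for a weight with $a=0$, and $\bar\lambda=0$ is allowed in (B).

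In the remaining cases, $v(\Lambda_{h,i-1})<v(x)<v(\Lambda_{h,i})$ with $1\leq d\leq p-2$. Then $\sigma=\sigma^-_{i-1}=(d,i)$ and $\sigma'=\sigma_i^+$ are as in (C), and $\lambda_\sigma=\lambda_{\sigma'}=0$. Scale the analytic function $g\mapsto\det(1-\alpha^{-1}U)$ for $M_g$ so that its reduction $\bar F$ is a non-zero regular function on $\mathrm{GL}_2$. On the diagonal torus, $\bar F$ is a multiple of $g_{11}^{e_\sigma}g_{22}^{-e_{\sigma'}}$. At least one of $e_\sigma,e_{\sigma'}$ equals $1$. So $\bar F$ is not a multiple of a power of $\det$, and hence it has zeros. Each of them lifts.

Suppose that $g_{11}\neq0$ at every zero of $\bar F$. By Lemma~\ref{zeros}, the zeros lie on finitely many irreducible hypersurfaces $g_{11}=c$ or $g_{11}=c\det g$ with $c\neq0$. So the zero locus is a union of such hypersurfaces. Each of them meets the torus in a non-empty proper closed subset. This is impossible, as $\bar F$ is a monomial or zero on the torus. Thus some zero has $g_{11}=0$, and
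\[
\bar V=\ind(\omega_2^{d+1})\otimes\omega^i=\ind(\omega_2^{h+1+i(p-1)}).\eqno\qed
\]

\section{Extension classes}

We prove Theorem~\ref{main}(2). Let $a=p-1$ and let $M^\circ$ be as in (D). Then $c_n=0$ for odd $n$, and $f_n$ is a unit for even $n\geq0$. Let $u(w)\in\cO[[w]]^*$ be the unit eigenvalue of $U$ for the twist of $M^\circ$ with $b\equiv0$. At $w=0$ we have $U=-\Pi$ on the line $\mathcal P^*$, so $u(0)=\pm1$. Put $\fl(M^\circ)=\br{2u'(0)/u(0)}$. The first part of the next lemma is a mod $p$ analogue of the Greenberg-Stevens formula.

\begin{lemma}\label{GS}
{\rm(a)} If $B(V)$ embeds in $M^\circ[1/p]$, then $\fl(V)=\fl(M^\circ)$.

{\rm(b)} If $\fl(V)\neq\infty$, then $B(V)$ embeds in some $M^\circ[1/p]$.

{\rm(c)} There is a family $M_y^\circ$, $y\in\cO$, with $F$ analytic in $y$ and $\fl(M_y^\circ)=\fl(M_0^\circ)\pm4\bar y$.
\end{lemma}

\begin{proof}
After twisting, we may assume that $b\equiv0$, with $u(0)=1$ in (a) and $\eta=1$ in (b).

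(a) Work over $\fp[w]/(w^2)$ with $\alpha=u(w)$. By \eqref{LWX}, every continuous function in our eigenspace is sent to a constant by some power of $U$. So $\lim u^{-n}U^n$ is an eigenfunctional taking $1$ to $1$. As in Lemma~\ref{zeros}, it extends to the principal series. Taking the coefficient of $w$, we get a $G$-map from the principal series to $\bar M^\circ$ which is non-zero on multiples of $w$. It kills $w$ times the constants, since $\bar M^\circ$ has no $K$-invariants. Hence $\bar M^\circ$ has socle $\mathrm{St}$ and contains $E_\ell$, where $\kappa\mu_{\alpha^2}=1+w\ell$. Thus $\ell(1+p)=1$ and $\ell(p)=\fl(M^\circ)$.

If $\bar M^\circ$ contained a second, independent $E_{\ell'}$, it would contain $E_v$, which has a $K$-fixed vector. Now apply (L3) to the lattice $B(V)\cap M^\circ$.

(b) Let $\Theta$ be the lattice in (L3). The $I_1$-invariants of $\bar\Theta$ form a line. So the projective envelopes of the dual of $\Theta$ for $K$ and for $I\rtimes\langle\Pi\rangle$ both restrict to its projective envelope for $I$. Identify them over the dual of $\Theta$, and dualize.

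(c) Let $\gamma$ be right translation by $\mathrm{diag}(1+p,1)$ on $\cI_\zeta$, and put $\partial=\gamma-\gamma^{-1}$. It commutes with $I$ and anticommutes with $\Pi_0$. Take $\Pi=-\Pi_0(1+y\partial)(1-y\partial)^{-1}$. Since $\gamma$ acts on constant functions by $(1+w)^{\pm1/2}$, this multiplies $u$ by $1\pm2yw$ modulo $(p,w)^2$.
\end{proof}

For odd $k\geq1$, put $\mathfrak y_k=\br{\mathfrak q_k/f_{k-1}}$.

\begin{lemma}\label{harmonic}
We have $\mathfrak y_k=\fl(M^\circ)+2H_{\{h_k/2\}}$.
\end{lemma}

\begin{proof}
Congruences in this proof are modulo elements of valuation greater than $1$. By \eqref{step}, $f_{k+1}/f_{k-1}\equiv1+\mathfrak y_k(w-W_k)$ for $v(w)\geq1$. The value of $\langle r\rangle$ at $w_s$ depends only on $s-r$, and equals $(s-r)\log(1+p)\,(1+O(p^2))$.

First let $k=1$ and $w=w_b$. By Lemma~\ref{classic}(b), or by Lemma~\ref{classic}(a) if $b=p-1$, the non-unit eigenvalues on $\mathcal P$ are $\pm p^{b+1}/u(w_b)$. Also $g_2=-A_{2b,b}^2$, and
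\[
A_{2b,b}(w_b)=p^b\prod_{j=1}^b\frac{b-j+jp}{j(p-1)}\,(1+O(p^2))=(-1)^bp^{b+1}\big(1+pbH_b+O(p^2)\big).
\]
The polar pieces of $\phi_2$ have valuation at least $\frac65$ at $w_b$. Indeed, $w_b$ is at distance $|p|$ from every pole but $W_{b+1}$, and there the distance is $|p|^2$ while $T'_{q+1}\geq2$. Therefore $f_2/f_0\equiv1-pb\,(\fl(M^\circ)+2H_b)$ at $w_b$. As $w_b-W_1\equiv-pb$, this is the claim for $k=1$.

Now let $k$ be even, and put $j=h_{k-1}/2$ and $j'=j+p-1$. Let $b_N$ be the value of \eqref{A} at $w_h$, which is independent of $h$. Comparing factors gives
\[
\frac{P_2}{P_{-2}}(W_k)=\Big(\frac{(A_{2j,j}A_{2j',j'})(W_k)}{p^{h_k}}\Big)^2=\Big(\frac{b_{j-1}\,b_{j+p}}{b_j\,b_{j+p-1}}\Big)^2\equiv\begin{cases}1+2p/j&\text{if } p\nmid j,\\1&\text{if } p\mid j.\end{cases}
\]
We have $W_k-W_{k\pm1}\equiv\pm p$. So \eqref{steptwo} gives $\mathfrak y_{k+1}=\mathfrak y_{k-1}-2/j$ if $p\nmid j$, and $\mathfrak y_{k+1}=\mathfrak y_{k-1}$ if $p\mid j$. The numbers $2H_{\{j\}}$ satisfy the same recursion, because $j'\equiv j-1$ and $H_{p-1}\equiv0$ mod $p$.
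\end{proof}

Suppose that the run stops at $h_k$. Then $k$ is odd, $\rho_{-1}$ is a unit, $|Z|=1$ and $v(Y)\geq v(\ep)$. The old error has positive valuation by \eqref{old}. By Lemma~\ref{rho}, so do the terms $O_LY^L$ in \eqref{goal}, and the terms $u'_LY^L$ with $L\neq1$. Hence a multiple of $F(w,\alpha^{-1})$, by a non-zero constant independent of $M^\circ$, reduces to
\[
\br{\left(\frac{x^2/C_h-1}{w-w_h}\right)}-\mathfrak y_k.
\]
By Lemmas~\ref{GS}(c) and \ref{harmonic}, $F(w,\alpha^{-1})$ vanishes for some $M_y^\circ$. So $B(V)$ embeds in $M^\circ_y[1/p]$ or in its twist by $\mu_{-1}$. Lemma~\ref{GS}(a) now gives the formula for $\fl(V)$.

Suppose that the run does not stop, and ends with $h_+=h_n$. Let $k$ be the odd one of $n-1$ and $n$. A move was made at $h_k$. If it was a left move, then $|x|>|\Lambda_k|$ just after it, since we did not stop. The later moves are right moves, and they preserve $|x|$. If it was a right move, then $|x|<|\Lambda_{k+1}|$ just after it. The later moves are left moves, and they do not increase $|x|$. In both cases the term of $F^J(x)$ with the even index in $\{n-1,n\}$ strictly dominates the other terms and the error. So $F(w,\alpha^{-1})\neq0$ for every $M^\circ$, and $\fl(V)=\infty$ by Lemma~\ref{GS}(b). \qed

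\section{Crystalline and semi-stable representations}\label{classical}

We prove Theorem~\ref{main}(3). Approach the given point by points $(w,\alpha)$ with $v(w-w_r)$ large and not an integer. In the crystalline case keep $\alpha$ fixed. In the semi-stable case use the curve in the theorem; it tends to $V_{r+2,\sL}$ in the Colmez-Chenevier space by \cite{CGY} (see \cite[\S2.2]{Gha22}). At these points we may make the first move at $r$. It is a left move, and it erases the initial choice of $h_+$. The only exception is $r=h_-$ in part (2). Then every move is a left move and the run never stops, by \eqref{Cbound}, in agreement with the statement.

It remains to pass to the limit. In the crystalline case, the later $C_h$ and the final $\Lambda_{h,i}$ have no pole at $w_r$. If $x$ becomes $0$ in a move at $h$, then $C_h(w_r)\neq0$, and none of the later functions vanishes at $w_r$. So no comparison is indeterminate. In the semi-stable case, the first move produces an $x$ vanishing at $s=r$. One continues with the values at $s=r$ of $x/(s-r)$, $\Lambda_{h,i}/(s-r)$ and $C_h/(s-r)^2$. The first is finite, and the others are non-zero or $\infty$. So again the limiting run has the same outcome as nearby runs. Local constancy completes the proof. \qed

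\medskip

Finally, we deduce Corollary~\ref{zigzag}. Take $w=w_r$, and move at $r_0$ as soon as this is allowed. All earlier moves are at weights $h\geq r_0+p^t(p-1)$, where $v(C_h)\geq r_0+t+2$ by \eqref{Cbound}. They are left moves, and after them $x=a_p(1+O(p^{t+2}))$. For $N<p$ and $t\geq1$,
\[
A_{r_0,N}(w_r)=p^N\binom{r-r_0+N}{N}\big(1+p(r-r_0)H_N+O(p^{t+2})\big).
\]
So the run in (1) ends with $h=r_0$ and $x=pc+O(p^{r_0/2+t+1})$. Moreover,
\[
\Lambda_{r_0,i}(w_r)\approx\frac{(-1)^ip^{i+1}(r_0-r)}{(i+1)\binom{r_0-i}{i+1}}
\]
has valuation $t+i+1<t+r_0/2+1$. This gives the conjecture and the constants, which agree with those of \cite{Gha22}. For $b=j=r_0/2$, part (2) and the expansion of $A_{r_0,j}$ give the formula for $\fl$. For $b=r_0=p-1$, all moves in (2) are at $h\geq2r_0$, where $v(C_h)>r_0$, so the run does not stop. \qed

\begin{thebibliography}{LTXZ}
\bibitem[Ber]{Ber} L. Berger, Repr\'esentations modulaires de $\mathrm{GL}_2(\qp)$ et repr\'esentations galoisiennes de dimension 2, Ast\'erisque 330 (2010).
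\bibitem[BGR]{BGR} S. Bhattacharya, E. Ghate, S. Rozensztajn, Reductions of Galois representations of slope 1, J. Algebra 508 (2018).
\bibitem[BGV]{BGV} S. Bhattacharya, E. Ghate, R. Vangala, Reductions of crystalline representations of fractional slope $<p-1$, arXiv:2607.00930.
\bibitem[BLZ]{BLZ} L. Berger, H. Li, H. J. Zhu, Construction of some families of 2-dimensional crystalline representations, Math. Ann. 329 (2004).
\bibitem[BM]{BM} C. Breuil, A. M\'ezard, Multiplicit\'es modulaires et repr\'esentations de $\mathrm{GL}_2(\zp)$ et de $\mathrm{Gal}(\br{\mathbb Q}_p/\qp)$ en $\ell=p$, Duke Math. J. 115 (2002).
\bibitem[BP19]{BP19} J. Bergdall, R. Pollack, Slopes of modular forms and the ghost conjecture, IMRN (2019).
\bibitem[BP26]{BP26} J. Bergdall, R. Pollack, On the variation of slopes over moduli stacks of Galois representations, arXiv:2609.12281.
\bibitem[CG]{CG} A. Chitrao, E. Ghate, Reductions of semi-stable representations using the Iwahori mod $p$ Local Langlands Correspondence, arXiv:2311.03740.
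\bibitem[CGY]{CGY} A. Chitrao, E. Ghate, S. Yasuda, Semi-stable representations as limits of crystalline representations, arXiv:2109.13676.
\bibitem[Che]{Che} G. Chenevier, Sur la densit\'e des repr\'esentations cristallines de $\mathrm{Gal}(\br{\mathbb Q}_p/\qp)$, Math. Ann. 355 (2013).
\bibitem[Col08]{Col08} P. Colmez, Repr\'esentations triangulines de dimension 2, Ast\'erisque 319 (2008).
\bibitem[Col10a]{Col10a} P. Colmez, La s\'erie principale unitaire de $\mathrm{GL}_2(\qp)$, Ast\'erisque 330 (2010).
\bibitem[Col10b]{Col10b} P. Colmez, Repr\'esentations de $\mathrm{GL}_2(\qp)$ et $(\varphi,\Gamma)$-modules, Ast\'erisque 330 (2010).
\bibitem[Eme]{Eme} M. Emerton, A local-global compatibility conjecture in the $p$-adic Langlands programme for $\mathrm{GL}_{2/\mathbb Q}$, Pure Appl. Math. Q. 2 (2006).
\bibitem[Gha21]{Gha21} E. Ghate, A zig-zag conjecture and local constancy for Galois representations, RIMS K\^oky\^uroku Bessatsu B86 (2021).
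\bibitem[Gha22]{Gha22} E. Ghate, Zig-zag for Galois representations, arXiv:2211.12114.
\bibitem[GM]{GM} E. Ghate, S. Majumder, Reductions of Galois representations of slope 2, arXiv:2610.19293.
\bibitem[GP]{GP} L. Guerberoff, C. Park, Semistable deformation rings in even Hodge-Tate weights, Pacific J. Math. 298 (2019).
\bibitem[KL]{KL} K. Kedlaya, R. Liu, On families of $(\varphi,\Gamma)$-modules, Algebra Number Theory 4 (2010).
\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao, B. Zhao, Slopes of modular forms and geometry of eigencurves, arXiv:2302.07697.
\bibitem[LWX]{LWX} R. Liu, D. Wan, L. Xiao, The eigencurve over the boundary of weight space, Duke Math. J. 166 (2017).
\bibitem[LXZ]{LXZ} R. Liu, B. Xie, Y. Zhang, Locally analytic vectors of unitary principal series of $\mathrm{GL}_2(\qp)$, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem[Pas10]{Pas10} V. Pa\v{s}k\=unas, Admissible unitary completions of locally $\qp$-rational representations of $\mathrm{GL}_2(F)$, Represent. Theory 14 (2010).
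\bibitem[Pas15]{Pas15} V. Pa\v{s}k\=unas, On the Breuil-M\'ezard conjecture, Duke Math. J. 164 (2015).
\bibitem[Wan]{Wan} L. Wang, The local and global ghost theorems in the non-generic case, arXiv:2609.16714.
\end{thebibliography}

\end{document}
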